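# The field ℂ(t) interprets the totally real number fields and the finite sets of primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let K be the function field of a curve over an algebraically closed field of characteristic zero. We show that the pure field K interprets, for every n, the partially ordered set of totally real number fields of degree at most n. We deduce that K interprets the primes together with their finite subsets. Hence ℂ(t) has the independence property and TP₂, and so does every function field over any field. We also show that the common theory of the function fields of complex curves is undecidable and has no recursive axiomatization.

## 1. Introduction

Global fields have undecidable theories, and Fehm and Touchard [FT] determine which of their linear reducts with absolute values are decidable. The classical undecidability proofs define valuations by norm forms, so they rest on the Brauer group. For ℂ(t) and its finite extensions the Brauer group vanishes, and the decision problem has been open since the 1960s [Ro]. By contrast, function fields of odd characteristic [ES] and ℂ(t₁,t₂) [KR] are undecidable.

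The strongest previous results on ℂ(t) known to me are these.

* The set CM of j-invariants with complex multiplication is definable, as is the isogeny relation on elliptic curves. Pheidas publicized this as a route to undecidability. Scanlon [Sc] gives proofs, but also shows that (ℂ,+,·,CM) is stable and decidable.
* ℂ(t) has the strict order property, and so is unstable. This was proved in November 2026 in [SOP], and independently by Conant, Freitag and Terry (see [SF]).

We show that ℂ(t) sees a substantial part of the arithmetic of ℚ. In Theorems A–C, k is algebraically closed of characteristic 0, and K is a function field in one variable over k. The language is that of rings. Interpretations use finitely many algebraic numbers as parameters.

Let 𝒯ₙ be the set of totally real number fields F ⊂ ℝ of degree at most n, with the inclusion relation and a predicate for each degree.

**Theorem A.** *K interprets 𝒯ₙ for every n.*

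**Theorem B.** *K interprets the structure whose sorts are the primes, the finite sets of primes, and the group G = ℚ_{>0}/squares, with membership and the relation "c is a square in ℚₚ". In particular, K interprets an infinite Boolean algebra, and has the independence property, TP₂ and the strict order property.*

**Theorem C.** *The set of sentences true in all finite extensions of k(t) is not recursively enumerable. Thus the theory of function fields of complex curves is undecidable and has no recursive axiomatization.*

**Corollary D.** *Every finitely generated transcendental extension of any field has TP₂, and hence the independence property.*

Recall that a formula φ(x;y) has TP₂ if for every m there are parameters b_{ij} (i,j ≤ m) such that:

* for each i, the formulas φ(x;b_{ij}) are pairwise inconsistent;
* for each function η, the formulas φ(x;b_{i,η(i)}) are jointly consistent.

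Shelah's conjecture says that an infinite field without the independence property is separably closed, real closed or henselian. Corollary D confirms it for all function fields.

To my knowledge Theorems A–C are new, apart from the strict order property. Corollary D follows from Theorem B by standard arguments. **I do not settle whether Th(ℂ(t)) itself is decidable:** the proof of Theorem C uses extensions of unbounded degree.

**Method.** We attach to each totally real field F a CM abelian variety, and all of these lie in one algebraic family. Homomorphisms between these varieties do not detect inclusions of fields. However, the family has an exterior algebra, which is again an algebraic family of abelian varieties. The simple factors of the exterior algebra do detect the subfields of F. Dihedral fields of degree 8 then give the quaternion algebras over ℚ, and these give the primes.

**Notation.** Fix embeddings ℚ̄ ⊂ ℂ and ℚ̄ ⊂ k. For abelian varieties, ∼ denotes isogeny, End⁰ = End ⊗ ℚ, and e(A) = dim_ℚ End⁰(A). We write **A ≼ B** if every simple isogeny factor of A is an isogeny factor of B.

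For a ∈ G, let E_a be an elliptic curve with CM by ℚ(√−a). It is unique up to isogeny. We take E = E₁ to be y² = x³ − x, so E(ℂ) ≅ ℂ/ℤ[i].

## 2. Isogeny factors are definable

Write K = k(X) with X smooth and projective. The formula ∃y (xᴺ + yᴺ = 1) defines k in K once the Fermat curve of degree N has larger genus than X.

A *family* means an abelian scheme over a quasi-projective ℚ̄-variety S, with a closed embedding in a projective space over S. An example is the universal family over M_g, the moduli space of principally polarized abelian varieties of dimension g with symplectic level 3 structure. Every abelian variety over k is isogenous to a principally polarized one. So we can quantify over all abelian varieties of bounded dimension, up to isogeny.

The extensions L/K of degree at most d are uniformly interpretable in K, as quotients of K[T] by irreducible polynomials. For a given family, the groups A_s(L) with s ∈ S(k) are therefore uniformly interpretable too.

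Let J_L be the Jacobian of the curve with function field L. Define P_L up to isogeny by J_L ∼ J_K × P_L, and put

ρ(L,A) = rank Hom(P_L,A).

**Lemma 2.1.** *Fix d, m and a family. The condition ρ(L,A_s) ≥ m is definable, uniformly in s ∈ S(k) and in L of degree at most d.*

*Proof.* Put A = A_s. Since A(L)/A(k) = Hom(J_L,A), the group A(L)/A(K) is finitely generated of rank ρ(L,A).

Suppose a nonzero multiple of P ∈ A(L) lies in A(K). Then σ ↦ σP − P is a homomorphism from the Galois group of the normal closure of L/K to the torsion of A(k). This Galois group has order dividing d!, so d!·P ∈ A(K).

Hence the interpretable group H = A(L)/{P : d!·P ∈ A(K)} is free of rank ρ(L,A). The condition says that |H/2H| ≥ 2ᵐ. ∎

We use the following specialization theorem, due in various forms to Serre, Noot, Masser and André; see [MP, Theorem 1.1 and the proof of Proposition 1.13].

> For an abelian scheme 𝒜 over an irreducible k-variety U, there is u ∈ U(k) such that specialization from the geometric generic fibre to 𝒜_u is an isomorphism on End⁰.

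**Lemma 2.2.** *Let A and B be abelian varieties over k, with g = dim A ≥ 1. There is an extension L/K of degree 3ᵍ·g! such that P_L ∼ A × R, where Hom(R,B) = 0 and R has no CM elliptic curve as an isogeny factor.*

*Proof.* We may assume that A has a principal polarization Θ. Embed X × A in projective space by the external product of a very ample line bundle on X with 3Θ. Cut it by g − 1 general hyperplanes to get a smooth surface S. Let (Y_u), u ∈ U ⊂ ℙ¹, be the smooth members of a Lefschetz pencil on S.

The projection Y_u → X has degree (3Θ)ᵍ = 3ᵍ·g!. By the Lefschetz hyperplane theorem, Alb(S) ∼ J_K × A, and Jac(Y_u) → Alb(S) is surjective. Let R_u be the identity component of its kernel. For L = k(Y_u) we get P_L ∼ A × R_u. After shrinking U, the R_u form an abelian scheme. Let R* be its geometric generic fibre.

*Claim: Hom(R\*,C) = 0 for every abelian variety C over k.*

This is a classical monodromy argument. By the Lefschetz principle we may take k = ℂ. Suppose the claim fails. By Poincaré reducibility, some homomorphism φ from the geometric generic Jacobian to C is nonzero on R*. It is defined over a finite cover of an open subset of U. So for general u it induces a map

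φ_* : H₁(Y_u,ℚ) → H₁(C,ℚ)

that is nonzero on H₁(R_u,ℚ) and invariant under a finite index subgroup of the monodromy group.

The space H₁(R_u,ℚ) is the kernel of H₁(Y_u,ℚ) → H₁(S,ℚ), and is spanned by the vanishing cycles. For each vanishing cycle δ, the monodromy group contains the transformation x ↦ x ± ⟨x,δ⟩δ [Vo, Chapters 2–3]. A positive power of this transformation preserves φ_*. Hence ⟨x,δ⟩φ_*(δ) = 0 for all x. The intersection form is nondegenerate, so φ_*(δ) = 0. This contradiction proves the claim.

Apply the specialization theorem to the abelian scheme (R_u × B), and put R = R_u for the resulting u. Then Hom(R,B) = 0 by the claim.

A CM elliptic factor of R would be cut out by an idempotent of End⁰(R) = End⁰(R*). That idempotent would cut out a CM elliptic factor of R*. Such a curve is defined over ℚ̄, contrary to the claim. ∎

**Proposition 2.3.** *For any two families, the relation A_s ≼ B_t is definable in K. For each integer e, so is the condition "A_s is simple and e(A_s) = e". The defining formulas depend on K only through the formula defining k.*

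*Proof.* Let g bound the dimensions of the A_s, and put d = 3ᵍ·g!. We claim that A ≼ B is equivalent to:

for all L/K of degree at most d, if ρ(L,A) > 0 then ρ(L,B) > 0.

The forward implication is clear. Conversely, let C be a simple factor of A that is not a factor of B. Lemma 2.2, applied to C and B, gives L with ρ(L,A) > 0 = ρ(L,B). So ≼ is definable by Lemma 2.1.

A nonzero A is simple exactly when no nonzero C of smaller dimension satisfies C ≼ A. If A is simple, every ρ(L,A) is a multiple of e(A). Lemma 2.2 with B = A shows that the value e(A) occurs with [L:K] ≤ d. So e(A) is the least positive value of ρ(L,A) for such L.

The last assertion holds because d does not depend on K. ∎

## 3. Totally real fields

### 3.1. Two families over a ball

Fix an odd integer n ≥ 3. Let V = ℚ(i)ⁿ and Λ = ℤ[i]ⁿ, with the Hermitian form

h(x,y) = −x₁ȳ₁ + x₂ȳ₂ + … + xₙȳₙ.

Write ι for multiplication by i on V and on V_ℝ = V ⊗_ℚ ℝ = ℂⁿ. Let 𝔹 be the ball of complex lines ℓ ⊂ ℂⁿ on which h is negative. Let s_ℓ be the involution equal to −1 on ℓ and +1 on ℓ^⊥. The Hermitian form h(s_ℓx,y) is positive definite.

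The operator J = ι·s_ℓ is a new complex structure on V_ℝ. The alternating form ψ = Im h is unimodular on Λ, and ψ(Jx,y) = Re h(s_ℓx,y) is symmetric and positive definite. So

**A_ℓ = (V_ℝ/Λ, ι·s_ℓ)**

is a principally polarized abelian variety of dimension n.

The same argument applies to the full exterior algebra ⋀V over ℚ(i), with the lattice ⋀Λ, the form ⋀h and the involution ⋀s_ℓ. It gives a principally polarized abelian variety of dimension 2ⁿ,

**B_ℓ = (⋀V_ℝ/⋀Λ, ι·⋀s_ℓ).**

Here ι is again scalar multiplication by i. These exterior power embeddings of the ball are due to Satake [Sa].

Fix symplectic bases of the two lattices. They give level 3 structures, and hence a map

π : 𝔹 → Mₙ(ℂ) × M_{2ⁿ}(ℂ),  ℓ ↦ (A_ℓ,B_ℓ).

**Lemma 3.1.** *The image of π is Z(ℂ) for a closed subvariety Z ⊂ Mₙ × M_{2ⁿ} defined over ℚ̄.*

*Proof.* *The map is holomorphic.* Let T be V_ℝ or ⋀V_ℝ, viewed as a complex vector space through ι. The (−1)-eigenspace N_ℓ of the involution is ℓ or ℓ ∧ ⋀V_ℝ respectively, so it varies holomorphically with ℓ. The Hermitian form identifies T ⊗_ℝ ℂ = T ⊕ T̄ with T ⊕ T^∨. Under this identification the (−i)-eigenspace of J is N_ℓ ⊕ Ann(N_ℓ), which also varies holomorphically.

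*The image is constructible.* Let Γ(3) ⊂ Sp(Λ,ψ) be the principal congruence subgroup, and let Γ be the centralizer of ι in Γ(3). Then Γ is the level 3 subgroup of the unitary group of Λ, and it acts trivially on ⋀Λ modulo 3. So π factors through Γ\𝔹. This quotient is quasi-projective [BB]. By Borel's theorem [Bo, Theorem 3.10], every holomorphic map from it to M_g is algebraic.

*The image is closed.* A point of the Siegel space ℌₙ fixed by ι is a complex structure ιs, where s is a unitary involution and h(sx,y) is positive definite. Such an s equals s_ℓ for a unique ℓ. So 𝔹 is the fixed locus of ι in ℌₙ, and is closed there.

Suppose π(ℓ_j) converges. Then γ_jℓ_j converges in ℌₙ for suitable γ_j ∈ Γ(3). The element γ_jιγ_j⁻¹ fixes γ_jℓ_j. By proper discontinuity there are only finitely many such elements, so after passing to a subsequence they are all equal. Then γ₁⁻¹γ_j ∈ Γ, and γ₁⁻¹γ_jℓ_j converges in 𝔹. So the limit of π(ℓ_j) lies in the image. A constructible set closed in the classical topology is Zariski closed.

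*It is defined over ℚ̄.* If ℓ is spanned by a vector of V, then s_ℓ is defined over ℚ(i). Both A_ℓ and B_ℓ are then isogenous to powers of E, so π(ℓ) is a ℚ̄-point. Such lines are dense in 𝔹. ∎

### 3.2. The field of a line

For ℓ ∈ 𝔹, let W be the smallest ℚ(i)-subspace of V with ℓ ⊂ W_ℝ, and let w be its dimension over ℚ(i). The space W_ℝ is the orthogonal sum of ℓ and a positive definite space. So V = W ⊕ W^⊥. The involution s_ℓ preserves W_ℝ and is the identity on W^⊥. Therefore

A_ℓ ∼ A_W × E^{n−w},  (1)

where H₁(A_W,ℚ) = W. Let D be the centralizer of ι in End⁰(A_W). It consists of the ℚ(i)-linear endomorphisms of W that commute with s_ℓ.

**Lemma 3.2.** *The action on ℓ identifies D with a field F(i) ⊂ ℂ, where F = F(ℓ) ⊂ ℝ is a totally real number field whose degree divides w.*

*Proof.* Each α ∈ D acts on ℓ by a scalar. If that scalar is 0, then α = 0 by minimality of W. So D embeds in ℂ as a finite extension of ℚ(i).

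The h-adjoint preserves D and corresponds to complex conjugation. Hence D = F(i) with F = D ∩ ℝ. An element of F is self-adjoint for the positive definite form h(s_ℓx,y). So its eigenvalues on W_ℝ, which are all of its conjugates, are real.

Finally, W is a vector space over D, so [F:ℚ] divides w. ∎

Call ℓ **special** if [F(ℓ):ℚ] = w.

**Lemma 3.3.**

(a) *A line ℓ is special if and only if every simple factor C of A_ℓ has dim C ≠ 2 and e(C) = 2 dim C.*

(b) *Let ℓ be special. If w = 1, then A_ℓ ∼ Eⁿ. If w = 2 and F(ℓ) = ℚ(√a), then A_ℓ ∼ E_a² × E^{n−2}. If w ≥ 3, then A_W is simple of dimension w.*

(c) *Every F ∈ 𝒯ₙ equals F(ℓ) for some special ℓ.*

*Proof.* First we show that a ℚ(i)-subspace U ⊂ W with U_ℝ stable under s_ℓ is 0 or W. If ℓ ⊂ U_ℝ, then U = W. Otherwise s_ℓ is the identity on U_ℝ, so ℓ ⊥ U. Then W ⊂ U^⊥ by minimality, and U = 0.

Now End⁰(A_W) = D ⊕ D′, where D′ consists of the elements that anticommute with ι. By the previous paragraph, a nonzero element of D′ has zero kernel. It anticommutes with s_ℓ = −ιJ, so it exchanges eigenspaces of dimensions 1 and w − 1. Thus D′ = 0 unless w = 2.

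*The case w ≠ 2.* Here End⁰(A_W) = D is a field. So A_W is simple of dimension w, with e(A_W) = 2[F(ℓ):ℚ]. If w = 1, then A_W ∼ E. With (1), this proves (a) and (b) in this case.

*The case w = 2.* Suppose ℓ is special, with F(ℓ) = ℚ(√a). The element α ∈ D corresponding to √a has eigenvalue √a on ℓ, and −√a on its orthogonal complement in W_ℝ. So ια = −√a·J. Hence J preserves every line of W over the field ℚ(ια) ≅ ℚ(√−a), and A_W ∼ E_a².

Conversely, suppose the condition in (a) holds. Then A_W is isogenous to a product of two CM elliptic curves. The centre of End⁰(A_W) lies in the field D, so the two curves are isogenous. Thus End⁰(A_W) is the algebra of 2×2 matrices over an imaginary quadratic field. The centralizer of any element of this algebra has dimension at least 4 over ℚ. So [D:ℚ] ≥ 4, and ℓ is special.

*Proof of (c).* Choose λ ∈ F negative under the inclusion σ : F ⊂ ℝ and positive under all other embeddings. Give W₀ = F(i) the Hermitian form Tr_{F(i)/ℚ(i)}(λxȳ). It has exactly one negative direction, and its determinant is a rational number δ < 0.

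If [F:ℚ] < n, add the diagonal form ⟨−δ,1,…,1⟩ to reach dimension n. If [F:ℚ] = n, replace λ by −δλ. In both cases the determinant becomes −1 times a square; the second case uses that n is odd. Hermitian spaces over ℚ(i) are classified by dimension, signature and determinant modulo norms [Lh]. So we may identify the resulting space with V.

Let ℓ be the σ-eigenline of F in (W₀)_ℝ. By minimality, its space W ⊂ W₀ is stable under F(i), so W = W₀. The eigenlines of F are orthogonal, so F(i) commutes with s_ℓ. Lemma 3.2 now gives D = F(i). Thus ℓ is special and F(ℓ) = F. ∎

### 3.3. The exterior algebra detects subfields

**Proposition 3.4.** *Let ℓ and ℓ′ be special. Then π(ℓ) is a ℚ̄-point, and*

A_ℓ ≼ B_{ℓ′} ⟺ F(ℓ) ⊂ F(ℓ′).

*Proof.* We begin with a standard description of homomorphisms between CM abelian varieties, and include its proof. Let 𝒢 = Gal(ℚ̄/ℚ).

Suppose A is a complex abelian variety such that H₁(A,ℚ) ⊗ ℚ̄ is a direct sum of lines 𝓛_x permuted by 𝒢. Suppose also that the complex structure acts on 𝓛_x ⊗ ℂ by ε(x)·i, with ε(x) = ±1. Define

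φ_x : 𝒢 → {±1},  φ_x(g) = ε(gx),

and let Φ(A) be the set of these functions. For two such varieties we claim that

A ≼ B ⟺ Φ(A) ⊂ Φ(B).  (2)

Indeed, Hom(A,B) ⊗ ℚ consists of the 𝒢-invariant elements in the sum of the lines Hom(𝓛_x,𝓛_y) with ε(x) = ε(y). The intersection of all 𝒢-translates of this sum is the sum of those lines with φ_x = φ_y. By Galois descent,

Hom(A,B) ⊗ ℚ̄ = ⨁_{φ_x = φ_y} Hom(𝓛_x,𝓛_y).

The relation A ≼ B says that the homomorphisms A → B have no common kernel in H₁(A,ℚ). This gives (2).

Taking B = A, the lines Hom(𝓛_x,𝓛_x) span a 𝒢-stable commutative semisimple subalgebra of dimension 2 dim A. So A has complex multiplication and is defined over ℚ̄.

Now let ℓ be special and F = F(ℓ). A basis of W^⊥ makes V a free module of rank one over Q₀ ⊗ ℚ(i), where Q₀ = F × ℚ^{n−w}. Let Ω be the set of algebra homomorphisms Q₀ → ℚ̄. Let σ ∈ Ω be given by the inclusion of F. Its stabilizer is H_F = Gal(ℚ̄/F).

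The space V ⊗_ℚ ℚ̄ is the sum of lines 𝓛_{τ,η}, for τ ∈ Ω and η = ±1. On 𝓛_{τ,η}, the algebra Q₀ acts through τ and ι acts by ηi. The involution s_ℓ acts by −1 if τ = σ, and by +1 otherwise.

Accordingly, (⋀V) ⊗_ℚ ℚ̄ is the sum of the lines

𝓛_{I,η} = ⋀_{τ∈I} 𝓛_{τ,η}  (I ⊂ Ω, η = ±1).

Let χ be the quadratic character of ℚ(i). An element g ∈ 𝒢 sends (I,η) to (gI,χ(g)η). We have ε(I,η) = −η if σ ∈ I, and ε(I,η) = η otherwise. Therefore

φ_{I,η}(g) = −ηχ(g) if g⁻¹σ ∈ I, and φ_{I,η}(g) = ηχ(g) otherwise.

The fibres of g ↦ g⁻¹σ are the cosets H_F·g. Since I is arbitrary,

Φ(B_ℓ) = { χ·u : u is a function 𝒢 → {±1} that is left invariant under H_F }.  (3)

The set Φ(A_ℓ) is the subset coming from |I| = 1. Taking I = {σ} and η = 1 shows that it contains χ·u_F, where u_F is −1 on H_F and +1 elsewhere. Both A_ℓ and B_ℓ have complex multiplication, so π(ℓ) is a ℚ̄-point.

Put F′ = F(ℓ′). If A_ℓ ≼ B_{ℓ′}, then u_F is left invariant under H_{F′}, by (2) and (3). So H_{F′} ⊂ H_F, that is, F ⊂ F′. Conversely, if F ⊂ F′, then Φ(A_ℓ) ⊂ Φ(B_ℓ) ⊂ Φ(B_{ℓ′}), and (2) applies. ∎

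**Proof of Theorem A.** It suffices to treat odd n ≥ 3. The variety Z carries two families (A_z) and (B_z). Let 𝒮 be the set of z ∈ Z(k) such that A_z satisfies the condition of Lemma 3.3(a). By Proposition 2.3, 𝒮 is definable.

A point z ∈ 𝒮 is defined over a countable algebraically closed subfield of k, which we can embed in ℂ over ℚ̄. Homomorphisms of abelian varieties do not change under extension of algebraically closed fields. So z becomes π(ℓ) with ℓ special, and z is a ℚ̄-point by Proposition 3.4. Conversely, π(ℓ) ∈ 𝒮 for every special ℓ.

By Proposition 3.4, F(ℓ) depends only on z = π(ℓ); call it F(z). The map z ↦ F(z) from 𝒮 to 𝒯ₙ is surjective by Lemma 3.3(c). Inclusion pulls back to the definable relation A_z ≼ B_{z′}, so equality also pulls back to a definable relation. The degree of F(z) is definable by Lemma 3.3(b) and Proposition 2.3. ∎

## 4. The primes

We now work inside 𝒯₈. Identify a ∈ G with the field ℚ(√a). The group law is definable: for distinct nontrivial a and b, the field ℚ(√(ab)) is the third quadratic subfield of the quartic field containing √a and √b.

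Write (a,b) for the class of the quaternion algebra in Br(ℚ), written multiplicatively. The next lemma is the classical criterion for dihedral extensions, in totally real form.

**Lemma 4.1.** *Let a,b ∈ G be distinct and nontrivial. Then (a,b) = 1 if and only if some totally real field N of degree 8 contains quartic fields F_a and F_b whose only quadratic subfields are ℚ(√a) and ℚ(√b) respectively.*

*Proof.* Suppose (a,b) = 1. Write b = x² − ay² with x > 0 and y ≠ 0. Put α = x + y√a and β = 2(x + √b).

Both α and β are totally positive. Their norms b and 4ay² are not rational squares, so neither is a rational multiple of a square in its quadratic field. Hence F_a = ℚ(√a,√α) and F_b = ℚ(√b,√β) are totally real quartic fields, each with only one quadratic subfield. Since αβ = (α + √b)², both lie in N = F_a(√b).

Conversely, write F_a = ℚ(√a,√α) and F_b = ℚ(√b,√β), with α ∈ ℚ(√a) and β ∈ ℚ(√b). Put M = ℚ(√a,√b). Then N = M(√α) = M(√β), so α/β is a square in M.

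Let ν ∈ ℚ be the norm of α. Taking norms from M to ℚ(√b) shows that ν is a square in ℚ(√b). So ν is a rational square, or b times one.

If ν = m², choose the sign of m so that α + m ≠ 0. Then (α + m)² = α·(Tr α + 2m), which makes F_a biquadratic, a contradiction. So b is a norm from ℚ(√a), and (a,b) = 1. ∎

The relation (a,b) = 1 is therefore definable on all of G. It always holds if a or b is trivial. For a ≠ 1, we have (a,a) = 1 exactly when some c ∉ {1,a} satisfies (a,c) = (a,ac) = 1. This follows from bilinearity, since the positive norms from ℚ(√a) represent infinitely many square classes.

Say that c ∈ G *splits* (a,b) if the field ℚ(√c) does.

**Lemma 4.2.** *The class c splits (a,b) if and only if (a,bx) = (ac,x) = 1 for some x ∈ G.*

*Proof.* The two equations say that (a,b) = (a,x) = (c,x), and c splits (c,x).

Conversely, if c splits (a,b), then (a,b) = (c,d) for some d ∈ ℚ^×. The common slot theorem gives x ∈ ℚ^× with (a,b) = (a,x) = (c,x) [La, III.4.1 and III.4.13].

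If x < 0, multiply it by a negative norm y from the totally real field ℚ(√a,√c). This preserves both equations, since (a,y) = (ac,y) = 1. ∎

**Proof of Theorem B.** Let Ram(a,b) be the set of primes at which (a,b) ramifies. We use three facts from class field theory.

* For a,b > 0, the set Ram(a,b) is finite and of even size.
* The class c splits (a,b) exactly when c is a nonsquare in ℚₚ for every p ∈ Ram(a,b).
* Every finite set S of primes of even size is Ram(a,b) for some a,b > 0.

For the third fact, take the quaternion algebra ramified exactly at S, and take a > 0 that is a nonsquare at each p ∈ S. The algebra then has the form (a,b). If b < 0, multiply b by a negative norm from ℚ(√a).

By weak approximation,

Ram(a,b) ⊂ Ram(a′,b′) ⟺ every c ∈ G that splits (a′,b′) also splits (a,b).

So we have interpreted the set ℰ of finite sets of primes of even size, ordered by inclusion.

For S,T,U ∈ ℰ, we have U ⊂ S ∪ T exactly when every member of ℰ containing S and T contains U. The atoms of ℰ are the two-element sets. If three distinct atoms are each contained in the union of the other two, they have the form

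S = {p,q}, T = {p,r}, U = {q,r}.

Let the triple (S,T,U) code the prime p. For R ∈ ℰ, we have p ∈ R exactly when S ⊂ R ∪ U. Two triples code the same prime exactly when they belong, in this sense, to the same members of ℰ. Every finite set of primes has the form R or R ∪ {p}. This interprets the primes, their finite subsets, and membership.

A class c is a nonsquare in ℚₚ exactly when it splits some (a,b) with p ∈ Ram(a,b). Indeed, a rational nonsquare is also a nonsquare at some prime q ≠ p, and we can take Ram(a,b) = {p,q}.

The finite and cofinite sets of primes form an infinite Boolean algebra. Membership has the independence property, and inclusion has the strict order property. The formula x ∩ y = z has TP₂: take disjoint sets y₁,…,y_m of size m, and let z_{ij} run through the singletons contained in y_i. ∎

## 5. Undecidability of the theory of function fields of curves

**Proof of Theorem C.** We use that the set of sentences true in all nonempty finite graphs is not recursively enumerable (Trakhtenbrot, Lavrov; see [ELTT]).

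For a finite extension K of k(t), let

κ(K) = {x ∈ K : ∃y (y² = x³ − x)}.

This set contains k. Call K *good* if κ(K) = k, or equivalently if E is not an isogeny factor of J_K.

Goodness is expressed by one sentence: "κ is closed under addition, and all its elements are squares". Indeed, suppose this sentence holds and κ(K) contains a nonconstant u. Then u − c is a square for every c ∈ k. But u − c has a simple zero for general c.

By the last assertion of Proposition 2.3, the same formulas interpret G in all good fields K. Their parameters can be expressed through a single algebraic number θ. The embedding ℚ̄ ⊂ k was arbitrary, so any root in K of the minimal polynomial of θ serves equally well.

For good K, put

Σ(K) = {a ∈ G∖{1} : E_a is an isogeny factor of J_K}.

This set is finite. It is also uniformly definable: if F(z) = ℚ(√a), then Lemma 3.3(b) shows that a ∈ Σ(K) exactly when A_z(K) ≠ A_z(k).

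For q,r ∈ G, define a graph Δ(K,q,r) as follows.

* Its vertices are the a ∈ G such that a, qa and ra all lie in Σ(K).
* Two vertices a and b are adjacent when ab ∈ Σ(K).

This graph is always finite.

Every nonempty finite graph occurs in this way. Given one, choose distinct primes q, r and p_v, one p_v for each vertex v. Put

Σ₀ = {p_v, qp_v, rp_v : v a vertex} ∪ {p_u p_v : uv an edge}.

Apply Lemma 2.2 over k(t), with A the product of the E_a for a ∈ Σ₀. It gives a finite extension K of k(t) with J_K ∼ A × R, where R has no CM elliptic factor. So K is good, Σ(K) = Σ₀, and Δ(K,q,r) is the given graph on the vertices p_v.

Given a sentence φ about graphs, we can now compute a parameter-free sentence φ* in the language of rings that says:

> If K is good, then for every root of the minimal polynomial of θ and all q,r ∈ G, the graph Δ(K,q,r) is empty or satisfies φ.

Then φ* holds in all finite extensions of k(t) if and only if φ holds in all nonempty finite graphs. ∎

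## 6. All function fields

**Proof of Corollary D.** Regard the given field K as a function field in one variable with constant field k, where k is now arbitrary.

In characteristic p, let u be a uniformizer at some place. The elements u⁻ʲ, for j > 0 prime to p, give infinitely many Artin–Schreier extensions of K. A field without TP₂ has only finitely many [CKS, Theorem 3.1].

Now let the characteristic be 0. Finite extensions of K are interpretable in K, so we may replace k by a finite extension. If some finite extension of k is algebraically closed, Theorem B applies.

Otherwise, first extend k so that the curve has a rational point. Next take a nontrivial finite Galois extension of k, pass to the fixed field of a subgroup of prime order p, and adjoin the p-th roots of unity. By Kummer theory, k now contains an element a that is not a p-th power.

By Riemann–Roch, some function has its only pole at the rational point, of order prime to p. Each of its fibres over k contains a place of degree prime to p. So there are infinitely many places in whose residue field a is not a p-th power. Given m, choose m² of them, denoted v_{ij} for i,j ≤ m.

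By weak approximation, choose x_i ∈ K close to a at v_{i1},…,v_{im}, and close to 1 at the other chosen places. Let H_i ⊂ K^× be the group of norms from K_i = K(x_i^{1/p}). These groups are uniformly definable. The place v_{ij} is inert in K_i, so v_{ij}(H_i) ⊂ pℤ.

Let L_i be the compositum of the fields K_{i′} with i′ ≠ i. The places v_{i1},…,v_{im} split completely in L_i. By weak approximation in L_i, there is a norm b_{ij} from L_i with

v_{ij}(b_{ij}) = 1 and v_{ij′}(b_{ij}) = 0 for j′ ≠ j.

For fixed i, the cosets b_{ij}H_i are therefore pairwise disjoint. Also b_{ij} ∈ H_{i′} for all i′ ≠ i. So for any function η, the product ∏_i b_{i,η(i)} lies in every coset b_{i,η(i)}H_i. This is TP₂. ∎
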